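\documentclass{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Rm}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ltr}{\ell_{\mathrm{tr}}}
\newcommand{\Gf}{\Gamma^{f}}
\newcommand{\Gb}{\Gamma^{b}}
\newcommand{\hC}{\hat{\mathfrak C}}
\newcommand{\bq}{\mathbf q}

\title{Long distance propagation of Helmholtz waves in random waveguides:\\
Gaussian speckle and its breakdown}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
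We determine the statistics of a beam transmitted through a wide, weakly disordered, two-dimensional waveguide. The model is the Helmholtz equation, with backscattering and evanescent modes, without absorption, and with no Gaussian assumption on the medium. The weak-coupling limit is taken first, and the number $N$ of propagating modes then tends to infinity. Let $L$ be the length of the disordered section and $\ltr$ the transport mean free path. For $\ltr\log N\ll L\ll N\ltr$, the transmitted field is circular complex Gaussian. For $L$ proportional to $N\ltr$, the Gaussian conjecture fails: the field converges to a universal mixture of Gaussians whose scintillation index exceeds one. Both facts follow from a universality theorem for the transmission eigenvalues. These obey Ohm's law and Dorokhov's bimodal law for all $\ltr\ll L\ll N\ltr$. At $L\asymp N\ltr$ they have the same limit as in the Dorokhov--Mello--Pereyra--Kumar model, although the isotropy hypothesis of that model does not hold.
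\end{abstract}

\section{Introduction}\label{sec:intro}

A coherent wave that has travelled far through a random medium is expected to look like a circular complex Gaussian field, with exponentially distributed intensity and scintillation index equal to one \cite{Goodman}. This Gaussian conjecture is understood for models that keep only forward-going waves. For the It\^o-Schr\"odinger equation, see \cite{FPS} for the Gaussian steady state, \cite{GS16} for fourth moments, and \cite{BN1} for a proof in the scintillation regime. Bal and Nair \cite{BN2} extended the proof to the paraxial equation with a Gaussian medium, and an extension to mixing media is announced in \cite{Waves}. As \cite{BN2} points out, these results leave the Helmholtz equation open.

Backscattering changes the long-distance problem. Most of the energy is reflected, and a transmitted wave crosses the same region many times. In a waveguide with $N$ propagating modes, the physics literature makes precise predictions; see the review \cite{Beenakker}. The total transmission should decay like $1/L$ and be carried by a small number of almost open channels \cite{Dorokhov84}. The speckle should be Gaussian while that number is large, and should stop being Gaussian near the localization length $N\ltr$ \cite{NvR,KK,vLBB}. Many of these predictions come from the Dorokhov--Mello--Pereyra--Kumar (DMPK) equation \cite{Dorokhov82,MPK}, which postulates that a thin slice of the medium couples all pairs of modes equally. The postulate is false for the Helmholtz equation, whose coupling rates depend on the two directions and blow up at grazing incidence. Formal arguments indicate that this should not matter \cite{MT,Nazarov,BF}.

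On the mathematical side, weak-coupling limits of waveguides with a fixed number of modes are classical. They are usually analyzed with backscattering neglected \cite[Chapter 20]{FGPS} or weak \cite{GS08}. For the Anderson model on a strip, the limiting stochastic equation of the transfer matrix was derived in \cite{BdR,VV,SV}, and it is not the DMPK one. The closest earlier work is that of Bachmann, Butz and De Roeck \cite{BBdR}. They reach the DMPK theory through a further limit that makes the channels equivalent, and they prove Ohm's law in that setting. To our knowledge, the DMPK predictions have not been proved when the channels remain inequivalent.

\medskip

The objective of this paper is to prove them for the equation
\begin{equation}\label{eq:H}
 (\partial_z^2+\partial_x^2)p+k^2\big(1+\eps\,\nu(z,x)\one_{[0,L/\eps^2]}(z)\big)p=0,\quad 0<x<W,\qquad p|_{x=0}=p|_{x=W}=0,
\end{equation}
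and to deduce the range of validity of the Gaussian conjecture. The wavenumber $k$ and the law of $\nu$ are fixed. We let $\eps\to0$ and then $W,L\to\infty$. The answer depends on the single parameter
\begin{equation}\label{eq:tau}
 \tau_N=\frac{2L}{\pi N\ltr},\qquad N=\lfloor kW/\pi\rfloor .
\end{equation}
We call $\tau_N\to0$ the \emph{diffusive regime} and $\tau_N\to\tau\in(0,\infty)$ the \emph{crossover regime}. The conjecture holds in the first and fails in the second.

The proof has three steps. First, the reflection matrix on the input side is a martingale. As a result, the evolution of the transmission eigenvalues involves only the channels that still transmit, and no large terms need to be cancelled. Second, all transmitting channels have the same distribution over the modes, given by a half-space transport problem. This property replaces isotropy, much as quantum unique ergodicity does for random band matrices \cite{BEYY}. Third, averages of certain ratios of determinants satisfy in the limit a closed parabolic equation, for which we prove a maximum principle. These ratios and their equation come from the supersymmetric approach \cite{Rejaei,BF}. The Riccati equation of the second step is the classical one of radiative transfer \cite{Chandra}.

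Section \ref{sec:description} describes the model. Section \ref{sec:main} states the results, and Section \ref{sec:proofs} proves them.

\section{Description of the wavefield, random medium, and scattering matrices}\label{sec:description}

The transverse modes are $\phi_j(x)=\sqrt{2/W}\sin(k_jx)$ with $k_j=\pi j/W$. For $j\le N$, set $\beta_j=(k^2-k_j^2)^{1/2}$ and $w_j=k/\beta_j$. We take $W$ such that $kW/\pi$ is transcendental and $kW/\pi-N\ge\frac14$. The second condition keeps the last mode away from cutoff. The first makes the $\beta_j$ linearly independent over $\mathbb Q$, because the functions $\sqrt{y-j^2}$ are linearly independent over $\mathbb Q(y)$.

\paragraph{Random medium.}
The field $\nu$ on $\Rm^2$ is real, bounded, measurable, centered and stationary, with a finite range of dependence. Its covariance $\mathfrak C$ is radial, and $\hC(\xi)=\int\mathfrak C(y)e^{-i\xi\cdot y}\mathrm dy$ is positive for $|\xi|\le2k$. An example is the centered indicator of a union of small discs with Poisson centers. With $e_\theta=(\cos\theta,\sin\theta)$, the transport mean free path is given by
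\begin{equation}\label{eq:ltr}
 \frac1{\ltr}=\frac{k^3}{8\pi}\int_0^{2\pi}(1-\cos\theta)\,\hC\big(k(e_\theta-e_0)\big)\,\mathrm d\theta .
\end{equation}

\paragraph{Source and transmitted field.}
A wave $\sum_{j\le N}\psi_j\beta_j^{-1/2}\phi_j(x)e^{i\beta_jz}$ is incident from the left, and nothing comes from the right. Up to exponentially decaying terms, the bounded solution of \eqref{eq:H} behind the disordered section is
\[
 p^{\rm out}(z,x)=\sum_{j\le N}(t^\eps\psi)_j\,\beta_j^{-1/2}\phi_j(x)e^{i\beta_jz}.
\]
This defines the transmission matrix $t^\eps$. Possible trapped modes do not affect it, and $\|t^\eps\|\le1$ by conservation of flux. The \emph{transmission eigenvalues} $T_1\ge\dots\ge T_N$ are the eigenvalues of $t^{\eps*}t^\eps$, and $G=\sum T_a$ is the \emph{conductance}. We assume that $\psi$ is deterministic, with
\begin{equation}\label{eq:psi}
 \max_j|\psi_j|^2\le C/N,\qquad \textstyle\sum_j|\psi_j|^2\ge c .
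\end{equation}
This covers a beam with a fixed nonzero profile $u_0\in C_c(\Rm)$, for which $\psi_j=\beta_j^{1/2}\int\phi_j(x)u_0(x-W/2)\mathrm dx$.

\paragraph{Weak-coupling model.}
Let $\Gf,\Gb$ be symmetric $N\times N$ matrices of forward and backward scattering rates, with $\Gf_{jj}=0$. Let $F$ be an anti-Hermitian and $Z$ a complex symmetric matrix Brownian motion. Their entries on and above the diagonal are independent and circular, with $|\mathrm dF_{jl}|^2=\Gf_{jl}\mathrm ds$ and $|\mathrm dZ_{jl}|^2=(1+\delta_{jl})\Gb_{jl}\mathrm ds$. The transfer matrix solves the Stratonovich equation
\begin{equation}\label{eq:M}
 \mathrm dM=\begin{pmatrix}\mathrm dF&-\mathrm d\bar Z\\-\mathrm dZ&\mathrm d\bar F\end{pmatrix}\circ M,\qquad M(0)=I .
\end{equation}
It maps the right- and left-going amplitudes $(a,b)$ at $0$ to those at $s$. The relations
\[
 a(s)=t\,a(0)+r\,b(s),\qquad b(0)=\tilde r\,a(0)+t^{T}b(s)
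\]
define the transmission matrix $t(s)$, which is invertible, and the symmetric reflection matrices $r(s),\tilde r(s)$. Since $M$ preserves $|a|^2-|b|^2$,
\[
 Q:=tt^*=I-rr^*,\qquad X:=t^*t=I-\tilde r^*\tilde r .
\]
We call a sequence of such models, with $N\to\infty$, \emph{admissible} if there are weights $w_j$ and fixed constants $c,C>0$ such that
\begin{equation}\label{eq:adm}
 1\le w_j\le C\sqrt{\frac N{N+1-j}},\qquad 0\le\frac{N\Gf_{jl}}{w_jw_l}\le C,\qquad c\le\sigma_{jl}:=\frac{N\Gb_{jl}}{w_jw_l}\le C,
\end{equation}
and if $\max_{j\ne l}|\sigma_{jl}-\sigma(j/N,l/N)|\to0$ for some continuous function $\sigma$ on $[0,1]^2$. The transmission eigenvalues of the DMPK model correspond to $w\equiv1$ and $\Gb_{jl}\equiv1/(N+1)$. Lemma \ref{lem:weak} shows that \eqref{eq:H} also leads to an admissible sequence.

\paragraph{Transport quantities.}
We identify vectors with diagonal matrices and set $\Lambda=(\Gf+\Gb)\one$ and $A=\Gf-\Lambda$. The reflection kernel of a slab of thickness $s$ in radiative transfer solves
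\begin{equation}\label{eq:Ric}
 \dot\rho=\Gb+A\rho+\rho A+\rho\Gb\rho,\qquad\rho(0)=0 .
\end{equation}
By Lemma \ref{lem:transport}, it has a limit $\rho_\infty$ as $s\to\infty$, and $\mathsf L=A+\Gb\rho_\infty$ is a Markov generator with a unique invariant probability vector $\varpi$. This vector is the distribution over modes of the flux leaving a thick slab. We write $\varpi(f)=\sum\varpi_jf_j$ and
\[
 \kappa=N\,\varpi\cdot\Gb\varpi .
\]

\section{Main results}\label{sec:main}

We consider sequences of parameters with $W\to\infty$, $L\to\infty$, $\tau_N\to\tau\in[0,\infty)$ and $\eps\le\eps_0(W,L)$. The positive threshold $\eps_0$, defined after Lemma \ref{lem:weak}, expresses that the weak-coupling limit is taken first.

\begin{theorem}[Diffusive regime]\label{thm:diff}
If $\tau=0$, then for every continuous function $f$ on $[0,1]$,
\[
 \tau_N\sum_aT_af(T_a)\longrightarrow\int_0^1f(T)\frac{\mathrm dT}{2\sqrt{1-T}}\qquad\text{in probability.}
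\]
In particular $G\sim\pi N\ltr/(2L)$.
\end{theorem}

These are Dorokhov's bimodal law, with density proportional to $1/(T\sqrt{1-T})$, and Ohm's law. They hold however slowly $L\to\infty$ and $L/N\to0$.

\begin{theorem}[Crossover regime]\label{thm:cross}
For each $\tau>0$ there is a nonzero random sequence $1\ge T_1(\tau)\ge T_2(\tau)\ge\dots\ge0$ in $\ell^1$, whose law depends only on $\tau$, such that $(T_a)_a\Rightarrow(T_a(\tau))_a$ in distribution in $\ell^1$.
\end{theorem}

We prove both theorems for the matrix $t(L)$ of every admissible sequence, with $\tau_N=\kappa L/N$. The limit in Theorem \ref{thm:cross} is therefore also the large-$N$ limit of the DMPK model. It is characterized by the parabolic equation \eqref{eq:dual} below.

To describe the wavefield, let $E_1,E_2,\dots$ be standard exponential variables, independent of each other and of $(T_a(\tau))_a$, and define
\[
 \mathcal T_0=1,\qquad\mathcal T_\tau=\tau\sum_aT_a(\tau)E_a\quad(\tau>0),\qquad
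 \mathsf K_N(x,y)=N^2\varpi(|\psi|^2)\sum_j\frac{\varpi_j}{\beta_j}\phi_j(x)\phi_j(y).
\]
The kernel $\mathsf K_N$ is bounded, and $\mathsf K_N(x,x)\ge c$ for $1\le x\le W-1$.

\begin{theorem}[Law of the wavefield]\label{thm:field}
Assume in addition that $L/\log N\to\infty$. Let the plane $z$ and the points $x_1,\dots,x_n$ depend on the parameters in any deterministic way such that $\mathsf K_N(x_i,x_j)\to\mathsf K_{ij}$. Then
\[
 N\sqrt{\tau_N}\,\big(p^{\rm out}(z,x_i)\big)_{i\le n}\ \Rightarrow\ \sqrt{\mathcal T_\tau}\;\mathcal Z
\]
in distribution and with all moments. Here $\mathcal Z$ is a circular complex Gaussian vector, independent of $\mathcal T_\tau$, with $\E\mathcal Z_i\bar{\mathcal Z}_j=\mathsf K_{ij}$.
\end{theorem}

The condition $L\gg\log N$ makes the ballistic wave negligible at every point.

\begin{corollary}[Scintillation]\label{cor:scint}
In the setting of Theorem \ref{thm:field}, let $I=|p^{\rm out}(z,x)|^2$ with $1\le x\le W-1$. Then
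\[
 \frac{\E I^2-(\E I)^2}{(\E I)^2}\longrightarrow1+2\,\frac{\operatorname{Var}\mathcal T_\tau}{(\E\mathcal T_\tau)^2}.
\]
For $\tau=0$, the limit is $1$ and the field is asymptotically Gaussian. For every $\tau>0$, the limit is larger than $1$ and the field is not asymptotically Gaussian.
\end{corollary}

\paragraph{Scaling in applications.}
The physical length and mean free path are $L/\eps^2$ and $\ltr/\eps^2$, so $\tau_N$ does not involve $\eps$. By Theorem \ref{thm:diff}, $1/\tau_N$ counts the transmitting channels. Gaussian speckle requires this number to be large, and a large number of modes is not enough.

\section{Proofs of the main results}\label{sec:proofs}

For matrices, $\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\rm tr}$ are the operator, Hilbert--Schmidt and trace norms, and $\odot$ is the entrywise product. For vectors, $\|f\|_m=(N^{-1}\sum|f_j|^m)^{1/m}$. From \eqref{eq:adm},
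\begin{equation}\label{eq:w}
 \|w\|_{3/2}\le C,\qquad\|w\|_\infty\le C\sqrt N,\qquad\textstyle\sum w_j^2\le CN\log N,\qquad cw\le\Lambda\le Cw .
\end{equation}
An event is \emph{very likely} if its complement has probability $O(N^{-n})$ for every $n$. For random quantities, $o(\cdot)$ and $O(\cdot)$ are understood in probability.

\subsection{Weak-coupling limit and transport problem}

Let $\nu_{jl}(z)=\int_0^W\nu(z,x)\phi_j(x)\phi_l(x)\mathrm dx$. Define $\Gf_{jl}$ for $j\neq l$, and $(1+\delta_{jl})\Gb_{jl}$, as
\begin{equation}\label{eq:rates}
 \frac{k^4}{4\beta_j\beta_l}\int_\Rm\E[\nu_{jl}(0)\nu_{jl}(z)]\cos\big((\beta_j\mp\beta_l)z\big)\mathrm dz,
\end{equation}
with the upper sign for $\Gf$ and the lower sign for $\Gb$. The next lemma is of a standard type; compare \cite{FGPS,Garnier07,SV}.

\begin{lemma}\label{lem:weak}
For fixed $W$ and $L$, $t^\eps\Rightarrow D\,t(L)$ as $\eps\to0$, where $t$ is defined by \eqref{eq:M} and \eqref{eq:rates}, and $D$ is a diagonal unitary matrix independent of $t(L)$. The rates \eqref{eq:rates} are admissible as $W\to\infty$.
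\end{lemma}

\begin{proof}
Constants may depend on $W$ and $L$ until the last paragraph. Write
\[
 p=\sum_{j\le N}\beta_j^{-1/2}\phi_j\,(a_je^{i\beta_jz}+b_je^{-i\beta_jz})+p_e,\qquad a_j'e^{i\beta_jz}+b_j'e^{-i\beta_jz}=0,
\]
where $p_e$ is the evanescent part. In the disordered section,
\[
 a_j'e^{i\beta_jz}=\frac{i\eps k^2}{2\sqrt{\beta_j}}\langle\phi_j,\nu p\rangle,\qquad
 p_e(z)=\eps k^2\int_0^{L/\eps^2}g(z-z')\nu(z')p(z')\mathrm dz' .
\]
The operator $g(z)=\sum_{j>N}(2\gamma_j)^{-1}e^{-\gamma_j|z|}\phi_j\otimes\phi_j$, with $\gamma_j^2=k_j^2-k^2$, decays exponentially in norm on $L^2(0,W)$. Let $y=(a,b)$ and $m=\sup_z|y|$. Since $\nu$ is bounded, $\|p_e(z)\|_{L^2}+|y'(z)|\le C\eps m$ for small $\eps$. In the integral for $p_e(z)$, we drop $p_e(z')$, replace $y(z')$ by $y(z)$, and integrate over all of $\Rm$. This gives
\[
 y'=(\eps H_1(z)+\eps^2H_2(z))y+e,\qquad\textstyle\int|e|\,\mathrm dz\le C\eps m .
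\]
Here $H_1=\left(\begin{smallmatrix}i\Omega^-&i\Omega^+\\-i\bar\Omega^+&-i\bar\Omega^-\end{smallmatrix}\right)$ with $\Omega^\mp_{jl}=\frac{k^2\nu_{jl}(z)}{2\sqrt{\beta_j\beta_l}}e^{-i(\beta_j\mp\beta_l)z}$. The entries of $H_2$ carry the same oscillating factors, multiplied by bounded stationary processes with exponentially decaying correlations. The mean $\bar H_2$ of $H_2$ over $z$ and over the medium is thus diagonal. It has the form $\diag(i\vartheta,-i\vartheta)$ with $\vartheta$ real, because $\E\langle\phi_j,\nu(0)g(z)\nu(z)\phi_j\rangle$ is real and even in $z$.

Let $M^\eps$ solve $M'=(\eps H_1+\eps^2\bar H_2)M$ with $M(0)=I$. We use the diffusion approximation theorem \cite{PK,Kushner} in the following form. Suppose that $H_1$ is a finite sum of factors $e^{i\omega z}$ times jointly stationary, bounded, centered processes with finite range of dependence. Then $M^\eps(\cdot/\eps^2)$ converges in law in $C([0,L])$ to the diffusion with generator
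\[
 \lim_{\ell\to\infty}\frac1\ell\int_0^\ell\!\int_0^\infty\E\big[\partial_{H_1(z)}\partial_{H_1(z+z')}\big]\mathrm dz'\mathrm dz+\partial_{\bar H_2},\qquad\partial_Hf(M)=\mathrm Df(M)[HM].
\]
The frequencies $\beta_j-\beta_l$ ($j\ne l$) and $\pm(\beta_j+\beta_l)$ ($j\le l$) are distinct and nonzero. The symmetric part of the generator therefore gives the noise in \eqref{eq:M}, plus an independent diagonal noise. The antisymmetric part consists of commutators of terms with opposite frequencies, and these are diagonal. Hence the limit solves \eqref{eq:M} with $F$ replaced by $F+iB$, where $B$ is an independent real diagonal Brownian motion with drift. The law of $(F,Z)$ is invariant under $(F,Z)\mapsto(\Theta F\Theta^*,\bar\Theta Z\Theta^*)$ for every diagonal unitary $\Theta$. So the limit is $\diag(e^{iB},e^{-iB})M$, where $M$ has the law of \eqref{eq:M} and is independent of $B$.

By tightness of $M^\eps$ and the law of large numbers, $\eps^2\int_0^z(M^\eps)^{-1}(H_2-\bar H_2)M^\eps\,\mathrm dz'$ is $o(1)$ uniformly in $z\le L/\eps^2$. Variation of constants and an integration by parts give $y(z)=M^\eps(z)y(0)+o(m)$. The lower right block of $M^\eps$ has an inverse of norm at most one. The conditions $a(0)=\psi$ and $b(L/\eps^2)=0$ then show that $t^\eps$ differs by $o(1)$ from the transmission matrix of $M^\eps(L/\eps^2)$. This proves the convergence, with $D=e^{iB(L)}$.

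Finally, $W\phi_j\phi_l=\cos(k_j-k_l)x-\cos(k_j+k_l)x$ and $\mathfrak C$ has compact support. Hence \eqref{eq:rates} equals
\begin{equation}\label{eq:rates2}
 \frac{k^2w_jw_l}{8W}\Big[(1+\delta_{jl})\hC(\beta_j\mp\beta_l,k_j-k_l)+\hC(\beta_j\mp\beta_l,k_j+k_l)+O(W^{-1})\Big]
\end{equation}
uniformly in $j,l$. The arguments of $\hC$ lie in the disc of radius $2k$. The bound on $w_j$ follows from $kW/\pi-N\ge\frac14$.
\end{proof}

We choose $\eps_0(W,L)$ so that, for $\eps\le\eps_0$, the laws of $t^\eps$ and $Dt(L)$ are within Wasserstein distance $e^{-N}$. It then suffices to prove the theorems for $Dt(L)$. From now on we work with an arbitrary admissible sequence.

\begin{lemma}\label{lem:transport}
The solution of \eqref{eq:Ric} increases entrywise to a symmetric stochastic matrix $\rho_\infty$, and $\sum_{j,l}(\rho_\infty-\rho(s))_{jl}\le CN/s$. For every vector $f$ and every set of indices $S$,
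\begin{equation}\label{eq:pi}
 \|e^{s\mathsf L}f-\varpi(f)\|_\infty\le2e^{-cs}\|f\|_\infty,\qquad\varpi(w\one_S)\le C(|S|/N)^{1/3},\qquad w_j\varpi_j\ge c/N .
\end{equation}
Moreover $c\le\kappa\le C$. For the rates \eqref{eq:rates}, $\kappa\to2/(\pi\ltr)$.
\end{lemma}

\begin{proof}
The derivative $\dot\rho$ solves a linear system with nonnegative off-diagonal coefficients as long as $\rho\ge0$, and $\dot\rho(0)=\Gb>0$. So $\rho$ is increasing. Since $A\one=-\Gb\one$, the vector $y=\one-\rho\one$ solves $\dot y=(A+\rho\Gb)y$. Hence $y\ge0$ and $\one\cdot\dot y=-y\cdot\Gb y\le-c(\one\cdot y)^2/N$. This proves the first statement.

We have $\mathsf L\one=0$ and $\mathsf L_{jl}\ge c/N$ for $j\ne l$, so the first bound in \eqref{eq:pi} is Doeblin's. Invariance reads $\Lambda\varpi=(\Gf+\rho_\infty\Gb)\varpi$, which gives
\[
 c/N\le w_j\varpi_j\le C\varpi(w)\,(w+\rho_\infty w)_j/N .
\]
A symmetric substochastic matrix contracts every norm $\|\cdot\|_m$. By H\"older's inequality, $\varpi(w\one_S)\le C\varpi(w)(|S|/N)^{1/3}$. Taking $S=\{w>J\}$ with $J$ large shows that $\varpi(w)\le2J$. This proves \eqref{eq:pi} and the bounds on $\kappa$.

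The matrix $\Gb-A$ is positive definite, since $f\cdot(\Gb-A)f\ge\frac12\sum\Gb_{jl}(f_j+f_l)^2\ge c\sum w_jf_j^2$. Let $\chi=(\Gb-A)^{-1}\one$. The stationary form of \eqref{eq:Ric} says that $\mathsf L^T(I+\rho_\infty)=(I-\rho_\infty)(A-\Gb)$. Hence $\mathsf L^T(I+\rho_\infty)\chi=0$, and so $(I+\rho_\infty)\chi=2(\one\cdot\chi)\varpi$. Taking the scalar product with $\Gb\varpi$ and using $\rho_\infty\Gb\varpi=-A\varpi$, we find
\[
 2(\one\cdot\chi)\,\varpi\cdot\Gb\varpi=\varpi\cdot(\Gb-A)\chi=1,\qquad\text{that is,}\qquad\kappa=\frac N{2\,\one\cdot\chi}.
\]
For the rates \eqref{eq:rates}, write $\beta_j=k\cos\theta_j$. By \eqref{eq:rates2} and Riemann sums, uniformly in $j$,
\[
 \big((\Gb-A)w^{-1}\big)_j=w_j\Big[\frac{k^3}{8\pi}\int_0^{2\pi}\hC\big(k(e_\theta-e_{\theta_j})\big)(\cos\theta_j-\cos\theta)\mathrm d\theta+o(1)\Big]=\frac1{\ltr}+o(w_j).
\]
Take the scalar product with $\chi$. Positive definiteness gives $\sum w_j\chi_j^2\le CN$, hence $\sum w_j|\chi_j|\le CN$. So $\one\cdot\chi=\ltr\sum w_j^{-1}+o(N)=\frac\pi4N\ltr+o(N)$.
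\end{proof}

The bounds on $\mathsf K_N$ stated in Section \ref{sec:main} follow from \eqref{eq:psi} and \eqref{eq:pi}.

\subsection{It\^o formulas and a priori estimates}

Let $\Lambda'_j=\Lambda_j+\Gb_{jj}$ and $\mathrm dK=\mathrm dF+r\,\mathrm dZ$. Differentiating the relations that define $t,r,\tilde r$ and passing to It\^o form gives
\begin{align}
 \mathrm dt&=(\mathrm dK-\tfrac12\Lambda'\mathrm ds)\,t,\qquad\qquad\mathrm d\tilde r=t^T\mathrm dZ\,t,\label{eq:t}\\
 \mathrm dr&=-\mathrm d\bar Z+\mathrm dF\,r+r\,\mathrm dF^T+r\,\mathrm dZ\,r-\big[\tfrac12(\Lambda'r+r\Lambda')+\Gf\odot r\big]\mathrm ds .\label{eq:r}
\end{align}
In particular, $\tilde r$ is a martingale. Products of two entries of $\mathrm dZ$ vanish, and
\begin{equation}\label{eq:table}
 \mathrm dZ^*B\,\mathrm dZ=\big[\diag\big(\Gb(B_{jj})_j\big)+\Gb\odot B^T\big]\mathrm ds .
\end{equation}
Set $P_{jl}=|r_{jl}|^2$, a symmetric substochastic matrix, and $G_w=\tr(wQ)$. Two consequences of \eqref{eq:w} are used repeatedly. The first is
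\begin{equation}\label{eq:ex}
 \sum_{j,l}w_jw_l|B_{jl}|^2\le\|B\|^2\sum_jw_j^2\le C\|B\|^2N\log N .
\end{equation}
The second concerns quadratic variations, the one on the right being taken in Hilbert--Schmidt norm:
\begin{equation}\label{eq:QV}
 |\tr(B\,\mathrm dK\,t)|^2\le CN^{-1/2}\|B\|^2G_w\,\mathrm ds,\qquad\|B\,\mathrm dK\,t\|_{\HS}^2\le CN^{-1/2}\|B\|_{\HS}^2G_w\,\mathrm ds .
\end{equation}
To obtain \eqref{eq:QV}, bound each rate by $CN^{-1/2}w_l$, where $l$ is the index adjacent to $t$, and us e $\|r\|\le1$.

For a real vector $f$, let $X[f]=t^*ft$, so that $X=X[\one]$ and $\tr X[f]=\tr(fQ)$. By \eqref{eq:t} and \eqref{eq:table},
\begin{equation}\label{eq:Xf}
 \mathrm dX[f]=X[(A+\Gb P)f]\,\mathrm ds+\mathcal E[f]\,\mathrm ds+\mathrm d\mathcal M[f],\qquad\mathrm d\mathcal M[f]=t^*(f\,\mathrm dK+\mathrm dK^*f)t,
\end{equation}
where $\mathcal E[f]=t^*[\Gb\odot(r^*fr)^T-\diag(\Gb_{jj}f_j)]t$. The rows of $t$ have norms $Q_{jj}^{1/2}$. Thus \eqref{eq:ex} and the Cauchy--Schwarz inequality give
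\begin{equation}\label{eq:E}
 \|\mathcal E[f]\|_{\rm tr}\le CN^{-1/3}\|f\|_\infty G_w .
\end{equation}
By \eqref{eq:QV}, the martingale $\mathcal M[f]$ in Hilbert--Schmidt norm, and $\tr(B\mathcal M[f])$ for $\|B\|\le1$, have quadratic variation at rate at most
\begin{equation}\label{eq:MQV}
 CN^{-1/2}\tr(f^2Q)\,G_w .
\end{equation}

For $q>-1$, define
\[
 \Psi_q=\log\det(I+qX),\qquad S_q=\partial_q\Psi_q,\qquad R_q=(I+qX)^{-1},\qquad a(q)=q(1+q).
\]
We apply It\^o's formula to $X=I-\tilde r^*\tilde r$ and use the identity $I+q\tilde rR_q\tilde r^*=(1+q)\bar R_q$. The drift of $\Psi_q$ is $-a(q)\tr(R_q\,\mathrm d\tilde r^*\bar R_q\,\mathrm d\tilde r)$, and its martingale part is $-2q\operatorname{Re}\tr(R_q\tilde r^*\mathrm d\tilde r)$. Let $X_j=X[e_j]$, a nonnegative matrix with trace $Q_{jj}$. By \eqref{eq:t} and \eqref{eq:table}, the drift and the brackets have the rates
\begin{align}
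 \mathsf d_q&=-a(q)\sum_{j,l}\Gb_{jl}\big[\tr(R_qX_j)\tr(R_qX_l)+\tr(R_qX_jR_qX_l)\big],\label{eq:drift}\\
 \mathsf b_{qq'}&=4qq'\operatorname{Re}\sum_{j,l}\Gb_{jl}\tr\big(R_q\tilde r^*\bar X_l\,\tilde rR_{q'}X_j\big).\label{eq:bracket}
\end{align}
The same formulas, divided by $q$ and $qq'$, apply at $q=q'=0$ to $G=\tr X$. So $G$ has drift $-\mathcal A$ and quadratic variation at rate at most $4\mathcal A$, where
\begin{equation}\label{eq:A}
 \mathcal A=\sum_{j,l}\Gb_{jl}\big(Q_{jj}Q_{ll}+|Q_{jl}|^2\big),\qquad cG^2/N\le\mathcal A\le CG_w^2/N .
\end{equation}
The quadratic variation of $\tilde r$ in Hilbert--Schmidt norm also has rate $\mathcal A$.

The next lemma shows that grazing modes carry little flux and that $G$ is of order $N/s$.

\begin{lemma}\label{lem:apriori}
There is a constant $K$ such that, very likely, $G_w\le KG$ on $[0,N^2]$. For fixed $J\ge1$ and any given $s\in[1,N^2]$, very likely
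\begin{equation}\label{eq:tail}
 \tr(w\one_{w>J}Q(s))\le CJ^{-1/2}G(s).
\end{equation}
For $s\le N^2$, we have $\E G\le CN/s$ and $\E G_w^n\le C_n(1+N/(1+s))^n$. For $1\le s\le C'N$, the expectation of $1/G(s)$ on the first event is at most $Cs/N$, with $C$ depending on $C'$.
\end{lemma}

\begin{proof}
Let $Y=G_w/G$, and let $\zeta$ be the first time at which $Y=K$. Since $Q_{jj}\le1$, H\"older's inequality gives $G_w/N\le C(G/N)^{1/3}$, that is, $Y^2G/N\le CY^{1/2}$. Before $\zeta$, the drift of $\log G$ is therefore at least $-CK^{1/2}-CK^2/N$, and its quadratic variation has rate at most $CK^2/N$. So, very likely,
\begin{equation}\label{eq:slow}
 |\log G(s)-\log G(s')|\le CK^{1/2}|s-s'|+N^{-1/4}\qquad\text{for }|s-s'|\le1,\ \ s,s'\le\zeta\wedge N^2 .
\end{equation}

Let $f_v=e^{-v\Lambda}w\one_{w>J}$. Then $\|f_v\|_\infty\le C\min(\sqrt N,1/v)$ and $\|f_v\|_3\le Cv^{-1/2}e^{-cJv}$. By H\"older's inequality,
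\[
 (\Gf+\Gb P)f_v\le Cw\,\|w\|_{3/2}\|f_v\|_3 .
\]
Fix $s$ and $\ell\le\min(s,1)$, and integrate the trace of \eqref{eq:Xf} over $s'\in[s-\ell,s]$ with the test vector $f_{s-s'}$. The damping term cancels. We bound the other terms by \eqref{eq:E}, \eqref{eq:MQV}, \eqref{eq:slow} and the exponential martingale inequality, using $f_v^2\le\|f_v\|_\infty w$. We obtain that, very likely, either $s>\zeta$ or
\begin{equation}\label{eq:duh}
 \tr(w\one_{w>J}Q(s))\le e^{-cJ\ell}G_w(s-\ell)+\big(CKJ^{-1/2}+N^{-1/5}\big)\sup_{[s-\ell,s]}G .
\end{equation}
Take $J=K/4$ and $\ell=\min(s,K^{-3/4})$, and note that $Y(0)=\|w\|_1$. For $K$ large, \eqref{eq:slow} and \eqref{eq:duh} give
\[
 Y(s)\le K/4+2\max\big(Ke^{-cK^{1/4}},\|w\|_1\big)+CK^{1/2}\le K/2 .
\]
Very likely, this holds at all points $s\le\zeta\wedge N^2$ of a grid of mesh $N^{-10}$. The drift and quadratic variation of $Y$ have rates at most $CN^4$, so very likely $Y$ varies by less than $1$ between neighboring grid points. Hence $\zeta>N^2$ very likely. With $K$ now fixed, \eqref{eq:duh} for $\ell=1$ gives \eqref{eq:tail}.

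The drift of $e^{G/4}$ is at most $-\mathcal Ae^{G/4}/8$. By \eqref{eq:A} and Jensen's inequality, $y=\E e^{G/4}$ satisfies $\dot y\le-cN^{-1}y\log^2y$. Thus $\E e^{G/4}\le e^{CN/s}$. Together with $G_w\le CN$, this gives the moment bounds. Before $\zeta$, the drift of $1/G$ is at most $C(1+1/G)/N$. Since $G(0)=N$, Gronwall's lemma gives the last claim.
\end{proof}

\subsection{All transmitting channels have the same profile}

We first show that the reflected intensities are deterministic in the cut norm
$\|E\|_\square=N^{-1}\sup|f\cdot Eg|$, where the supremum is over $\|f\|_\infty,\|g\|_\infty\le1$.

\begin{lemma}\label{lem:reflection}
For $1\le\ell\le s$, $\ \E\|P(s)-\rho_\infty\|_\square\le C(\ell^{-1}+\ell N^{-1/5})$.
\end{lemma}

\begin{proof}
Apply It\^o's formula to $f\cdot Pg=\tr(frgr^*)$, using \eqref{eq:r} and \eqref{eq:table}. This gives
\[
 \mathrm dP=(\Gb+AP+PA+P\Gb P+\mathcal E')\mathrm ds+\mathrm d\mathcal M' .
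\]
The terms collected in $f\cdot\mathcal E'g$, and the rate of quadratic variation of $f\cdot\mathcal M'g$, are bounded by sums of the form $CN^{-1}\sum w_jw_l|B_{jl}||B'_{jl}|$. Here $B,B'$ are products of $r,\bar r,f,g$ or the identity. By \eqref{eq:ex}, these two quantities are at most $C\log N\,\|f\|_\infty\|g\|_\infty$ and $C\log N\,\|f\|^2_\infty\|g\|^2_\infty$, respectively.

For $u\in[s-\ell,s]$, let $\mathcal N(u)=\int_{s-\ell}^ue^{-(u-u')\Lambda}\,\mathrm d\mathcal M'(u')\,e^{-(u-u')\Lambda}$. Suppose that $|f|\le w$ and $|g|\le1$. Since $\int_0^\infty\|e^{-v\Lambda}w\|_\infty^2\mathrm dv\le C\sqrt N$, the variable $f\cdot\mathcal N(u)g$ is sub-Gaussian with variance proxy $C\sqrt N\log N$. A union bound over the $4^N$ extreme pairs $(f,g)$ gives
\begin{equation}\label{eq:N}
 \E\sup_{|f|\le w,\,|g|\le1}|f\cdot\mathcal N(u)g|\le CN^{4/5}.
\end{equation}
Write $\rho=\rho(u-s+\ell)$. The difference $E=P-\rho-\mathcal N$ solves
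\[
 \dot E=(A+P\Gb)E+E(A+\rho\Gb)^T+(\Gf+P\Gb)\mathcal N+\mathcal N(\Gf+\Gb\rho)+\mathcal E',\qquad E(s-\ell)\ge0 .
\]
The propagators of $A+P\Gb$ and $A+\rho\Gb$ have nonnegative entries and column sums at most one. Their transposes therefore preserve the set $0\le f\le1$. For such $f$, both $(\Gf+\Gb P)f$ and $(\Gf+\Gb\rho)f$ are at most $Cw$. Duhamel's formula, applied pathwise, and \eqref{eq:N} yield
\[
 \E\sup_{0\le f,g\le1}f\cdot(\rho(\ell)-P(s))g\le C\ell N^{4/5}.
\]
By Lemma \ref{lem:transport}, we may replace $\rho(\ell)$ by $\rho_\infty$ at a cost $CN/\ell$. The bound in the opposite direction follows from $\one\cdot P\one\le N=\one\cdot\rho_\infty\one$, after writing $\one\one^T=fg^T+(\one-f)\one^T+f(\one-g)^T$.
\end{proof}

In the rest of this subsection, $N\to\infty$ and $s\to\infty$ along an arbitrary sequence with $s\le N^2$. By Lemma \ref{lem:apriori} and \eqref{eq:A}, $G=o(N)$ and, for every fixed $\ell$,
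\begin{equation}\label{eq:frozen}
 \sup_{u\in[s-\ell,s]}|G(u)/G(s)-1|=o(1),\qquad\|X(s)-X(s-\ell)\|_{\HS}=O(G/\sqrt N).
\end{equation}

\begin{proposition}\label{prop:profile}
Let $f$ be real and deterministic with $|f|\le Cw$, and set $\Delta=X[f]-\varpi(f)X$ at length $s$. Then
\[
 \|\Delta\|_{\HS}=o(G),\qquad\tr(B\Delta)=o(G),\qquad\max_jw_jQ_{jj}=o(G).
\]
Here $B$ is either deterministic with bounded norm, or equal to $R_q(s)$ for a fixed $q>-1$.
\end{proposition}

\begin{proof}
By \eqref{eq:pi} and \eqref{eq:tail}, the part $f\one_{w>J}$ contributes at most $CJ^{-1/2}G$ to $\|\Delta\|_{\rm tr}$. We may therefore assume that $|f|\le1$ and $\varpi(f)=0$. Let $f_v=e^{v\mathsf L}f$, so that $|f_v|\le1$. For fixed $\ell$, \eqref{eq:Xf} gives
\[
 \Delta=X[f_\ell](s-\ell)+\int_{s-\ell}^s\Big(X[\Gb(P-\rho_\infty)f_{s-u}]+\mathcal E[f_{s-u}]\Big)\mathrm du+\int_{s-\ell}^s\mathrm d\mathcal M[f_{s-u}].
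\]
The first term has trace norm at most $2e^{-c\ell}G(s-\ell)$. For the second, split the modes at $w=J$ to obtain
\[
 |\Gb(P-\rho_\infty)f_v|\le Cw\,\big(J\|P-\rho_\infty\|_\square+J^{-1/2}\big).
\]
By Lemmas \ref{lem:apriori} and \ref{lem:reflection} and by \eqref{eq:E}, the second term is $o(G)$ in trace norm. By \eqref{eq:MQV}, the martingale is $o(G)$ in Hilbert--Schmidt norm. So is its trace against any bounded matrix $B$ that is known at length $s-\ell$. Letting $N\to\infty$ and then $\ell\to\infty$ proves the claims for $\|\Delta\|_{\HS}$ and for deterministic $B$.

For $B=R_q(s)$, we use $R_q(s-\ell)$ instead. Since $\|\Delta\|_{\HS}\le\sqrt G$, the error is $O(G\sqrt{G/N})=o(G)$ by \eqref{eq:frozen}.

Finally, divide the indices into $m$ consecutive blocks $S$ of nearly equal size. Then $\max_jw_jQ_{jj}\le\max_S\tr X[w\one_S]\le Cm^{-1/3}G+o(G)$, and $m$ is arbitrary.
\end{proof}

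This property makes the evolution of the eigenvalues asymptotically autonomous.

\begin{proposition}\label{prop:generator}
For fixed $q,q'>-1$,
\begin{align*}
 \tfrac N\kappa\,\mathsf d_q&=-a(q)\,(S_q^2-\partial_qS_q)+o(G^2),\\
 \tfrac N\kappa\,\mathsf b_{qq'}&=4\Big[(1+q)S_q+(1+q')S_{q'}-G-\frac{a(q)S_q-a(q')S_{q'}}{q-q'}\Big]+o(G^2).
\end{align*}
The quotient is a derivative when $q=q'$, and the errors are bounded by $CG_w^2$.
\end{proposition}

\begin{proof}
Each of the three sums in \eqref{eq:drift} and \eqref{eq:bracket} has the form $\sum\Gb_{jl}\mathcal B(X_j,X_l)$, where $\mathcal B$ is real-bilinear and $|\mathcal B(X_j,X_l)|\le CQ_{jj}Q_{ll}$. Given $\eta>0$, choose finitely many blocks $S$ such that $\sigma_{jl}$ is within $\eta$ of a constant $\sigma_{SS'}$ for $j\in S$, $l\in S'$, $j\ne l$. The terms with $j=l$ are negligible, because $\sum(w_jQ_{jj})^2=o(G^2)$. Thus
\[
 N\sum_{j,l}\Gb_{jl}\mathcal B(X_j,X_l)=\sum_{S,S'}\sigma_{SS'}\,\mathcal B\big(X[w\one_S],X[w\one_{S'}]\big)+O(\eta G^2)+o(G^2).
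\]
By Proposition \ref{prop:profile}, we may replace $X[w\one_S]$ by $\varpi(w\one_S)X$. We use the trace estimate for the first form and the Hilbert--Schmidt estimate for the other two. By \eqref{eq:pi}, $\sum\sigma_{SS'}\varpi(w\one_S)\varpi(w\one_{S'})=\kappa+O(\eta)+o(1)$. So the left-hand side equals $\kappa\mathcal B(X,X)+o(G^2)$.

Since $\tilde r^*\bar X\tilde r=X(I-X)$, the three values of $\mathcal B(X,X)$ are
\[
 S_q^2,\qquad-\partial_qS_q,\qquad\sum_a\frac{T_a^2(1-T_a)}{(1+qT_a)(1+q'T_a)} .
\]
Partial fractions in the last sum give the stated form.
\end{proof}

\subsection{Convergence of the transmission eigenvalues}

We encode the eigenvalues by the measure $\mathfrak m=\sum T_a\delta_{T_a}$ on $[0,1]$. Then $G$ is its mass and $\Psi_q=\int T^{-1}\log(1+qT)\,\mathrm d\mathfrak m$.

\begin{proof}[Proof of Theorem \ref{thm:diff}]
For $u>0$, consider the measure $\tau_N\mathfrak m(uL)$ and the functions $\lambda_q(u)=\tau_N\Psi_q(uL)$. On compact subsets of $(0,\infty)$, all moments of $\tau_NG_w(uL)$ are bounded by Lemma \ref{lem:apriori}. By Proposition \ref{prop:generator}, the drift of $\lambda_q$ is $-a(q)(\partial_q\lambda_q)^2+o(1)$, because $\tau_N^2|\partial_qS_q|\le C\tau_N^2G$. Its quadratic variation is $O(\tau_N)$. The same holds for the mass $\tau_NG$. The measure-valued process is therefore tight, and every limit solves
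\begin{equation}\label{eq:Burgers}
 \partial_u\lambda_q=-q(1+q)(\partial_q\lambda_q)^2 .
\end{equation}
Expand $\lambda_q=\sum_{n\ge1}(-1)^{n-1}\mu_nq^n/n$, where $\mu_n$ is the moment of order $n-1$ of the limiting measure. Then $\dot\mu_1=-\mu_1^2$. Lemma \ref{lem:apriori} gives $\E[1/\mu_1(u)]\le Cu$ for $u\le1$, which forces $\mu_1=1/u$. For $n\ge2$, $\dot\mu_n+2n\mu_n/u$ is a polynomial in $\mu_1,\dots,\mu_{n-1}$. The homogeneous solution $u^{-2n}$ is excluded by $0\le\mu_n\le1/u$, so the limit is unique. The function
\[
 \frac{\operatorname{arcsinh}^2\sqrt q}{u}=\frac1u\int_0^1\frac{\log(1+qT)}T\,\frac{\mathrm dT}{2\sqrt{1-T}}
\]
solves \eqref{eq:Burgers} and satisfies these constraints. We conclude by taking $u=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cross}]
We use $\tau=\kappa s/N$ as the evolution variable. Let $\mathbb T$ be the space of finite measures $g_0\delta_0+\sum T_a\delta_{T_a}$ on $[0,1]$, with $g_0\ge0$ and the weak topology. It is closed, and its subsets $\{G\le C\}$ are compact. On $\mathbb T$, the function $e^{\Psi_q}=e^{qg_0}\prod(1+qT_a)$ is continuous. It is entire in $q$, with $j$th Taylor coefficient at most $G^j/j!$.

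\emph{Step 1: a closed equation.} Fix $n\ge1$. Let $\alpha_i=1$ for $i\le n$ and $\alpha_i=-\frac12$ for $n<i\le3n$. Define
\[
 \Phi_{\bq}=\exp\sum_{i=1}^{3n}\alpha_i\Psi_{q_i},\qquad\bq\in\mathcal O=[-1,0]^n\times[0,\infty)^{2n}.
\]
Then $0\le\Phi\le1$, and its derivatives of order $j$ in $\bq$ are at most $C_j(1+G)^j$ on $\mathcal O$. When all $q_i>-1$, the drift of $\Phi$ in the variable $\tau$ is
\[
 \Phi\,\frac N\kappa\Big(\sum_i\alpha_i\mathsf d_{q_i}+\frac12\sum_{i,j}\alpha_i\alpha_j\mathsf b_{q_iq_j}\Big).
\]
We insert Proposition \ref{prop:generator}. The first three terms of the bracket cancel because $\sum\alpha_i=0$. We also have $2\alpha_i^2-\alpha_i=1$, $\partial_i\Phi=\alpha_iS_{q_i}\Phi$ and $\partial_i^2\Phi=(\alpha_i^2S_{q_i}^2+\alpha_i\partial_qS_{q_i})\Phi$. It follows that the drift is $\mathcal D\Phi+o(G^2)$, where $\mathcal D=\sum_i\mathcal D_i+\sum_{i<j}\mathcal D_{ij}$ acts on the variable $\bq$ by
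\[
 \mathcal D_i=-\frac{a(q_i)}{\alpha_i}\partial_i^2-2\alpha_ia'(q_i)\partial_i,\qquad
 \mathcal D_{ij}=-4\,\frac{\alpha_ja(q_i)\partial_i-\alpha_ia(q_j)\partial_j}{q_i-q_j}.
\]
The function $\mathcal D_{ij}\Phi$ extends continuously to $\mathcal O$. Near $q_i=q_j>-1$, it is $-4\alpha_i\alpha_j\Phi$ times a divided difference of $a(q)S_q$. Near $q_i=q_j=-1$, it is the difference quotient of a smooth antisymmetric function. Locally in $\bq$, we have $|\mathcal D\Phi|\le C(1+G)^3$.

On compact subsets of $\tau>0$, the laws of $\mathfrak m$ are tight and the functions $\E\Phi_{\bq}$ are equicontinuous in $\tau$. The functions $\Phi_{\bq}$ with $q_i=0$ for $i>n$ and $q_i>-1$, for all $n$, are closed under products and separate the points of $\mathbb T$. They therefore determine laws. Along a subsequence, the law of $\mathfrak m$ thus converges, locally uniformly in $\tau$, to a continuous family $\mathbb P_\tau$. By dominated convergence,
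\begin{equation}\label{eq:dual}
 \partial_\tau\E_\tau\Phi_{\bq}=\mathcal D\,\E_\tau\Phi_{\bq},\qquad\tau>0 .
\end{equation}
This holds first when all $q_i>-1$, and then on all of $\mathcal O$ by continuity. By Lemma \ref{lem:apriori}, $\E_\tau[1/G]$ is bounded for bounded $\tau$. By Theorem \ref{thm:diff} and a diagonal argument, $\tau G\to1$ in $\mathbb P_\tau$-probability as $\tau\to0$.

\emph{Step 2: uniqueness.} Let $\mathbb P_\tau$ and $\mathbb P'_\tau$ be two such limits, possibly coming from different admissible sequences. Set $U(\tau,\bq)=(\E_\tau-\E'_\tau)\Phi_{\bq}$.

Since $\Phi\le(1+q_iG)^{-1/2}$ for $i>n$, $U\to0$ as $|\bq|\to\infty$, uniformly for bounded $\tau$. Let $\varrho=\sum|\alpha_iq_i|$. Then $\Phi\le e^{-c\min(1,\varrho)G}$, and $\log\Phi=-\varrho G(1+O(\varrho))$ for small $\varrho$. Hence $\sup_{\bq}|\Phi-e^{-\varrho/\tau}|\to0$ in probability as $\tau\to0$, under both laws. So $U\to0$ uniformly as $\tau\to0$.

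Suppose that $U-\eta\tau$ has a positive supremum on $(0,\tau_1]\times\mathcal O$ for some $\eta>0$. The supremum is attained, and $\partial_\tau U\ge\eta$ at a maximum point. We show that $\mathcal DU\le0$ there, which contradicts \eqref{eq:dual}. For every $i$, either $a(q_i)=0$, or $q_i$ is interior and $\partial_iU=0$. Thus $\mathcal D_{ij}U=0$ whenever $q_i\ne q_j$. The remaining terms fall into three groups.
\begin{itemize}
\item If $q_i$ is interior, then $-a(q_i)/\alpha_i>0$ and $\mathcal D_iU\le0$. If moreover $q_j=q_i$, then $\alpha_j=\alpha_i$, and $\mathcal D_{ij}U=-2\alpha_ia(q_i)(\partial_i-\partial_j)^2U\le0$.
\item If $q_i=-1$, then $\mathcal D_iU=2\partial_iU\le0$. If also $q_j=-1$, then $\mathcal D_{ij}U=4\partial_iU\le0$.
\item Let $J_0$ be the set of indices with $q_i=0$, and let $V=(\E_\tau-\E'_\tau)[G\Phi_{\bq}]$. For $i,j\in J_0$, we have $\partial_iU=\alpha_iV$, $\mathcal D_iU=-2\alpha_i^2V$ and $\mathcal D_{ij}U=-4\alpha_i\alpha_jV$. The point $0$ is a right endpoint when $\alpha_i>0$ and a left endpoint when $\alpha_i<0$. So $V\ge0$ if $J_0\ne\emptyset$. These terms add up to $-2(\sum_{J_0}\alpha_i)^2V\le0$.
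\end{itemize}
Hence $U\le0$, and $U=0$ by symmetry. The limit $\mathbb P_\tau$ is thus unique and independent of the admissible sequence.

\emph{Step 3: no mass at zero.} For $q>0$, Proposition \ref{prop:generator} gives in the limit
\[
 \partial_\tau\E_\tau\Psi_q=-a(q)\,\E_\tau[S_q^2-\partial_qS_q]\le-q^2\,\E_\tau g_0^2 .
\]
Since $0\le\Psi_q\le qG$, integrating in $\tau$ and letting $q\to\infty$ shows that $\E_\tau g_0=0$ for almost every $\tau$. The function $\E_\tau g_0=\lim_{q\to\infty}\E_\tau\Psi_q/q$ is nonincreasing in $\tau$, so it vanishes identically. Convergence in $\mathbb T$ to a measure with $g_0=0$ is convergence of the eigenvalues in $\ell^1$. The limit is nonzero because $\E_\tau[1/G]<\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:field}}

We use two symmetries. The invariance of the noise noted in Lemma \ref{lem:weak} shows that $t$ has the law of $\Theta t\Theta^*$ for every diagonal unitary $\Theta$. Reflecting the slab reverses the order of the increments in \eqref{eq:M}, replaces $(F,Z)$ by $(-\bar F,-\bar Z)$, and replaces $t$ by $t^T$. Hence $t^T$ has the law of $t$, and Proposition \ref{prop:profile} also applies to $t^T$.

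The next lemma says that the two ends of the slab are incoherent with each other.

\begin{lemma}\label{lem:incoherent}
Let $t=t(L)$ with $L/\log N\to\infty$, and let $f$ be complex and deterministic. If $|f|^2\le Cw$, then $\sqrt{\tau_N}\tr(ft)\to0$ in every $L^n(\mathbb P)$. If $|f|\le C$, then
\[
 \tau_N\sum_j|t_{jj}|^2=o(1),\qquad\tau_N\tr(ftft)=o(1),\qquad\tau_N\|tft\|_{\HS}=o(1).
\]
\end{lemma}

\begin{proof}
Let $f_v=fe^{-v\Lambda'/2}$ and $\delta(s)=N^2e^{-cs}+N^{-1/3}(1+N/(1+s))$. Then $\tau_N\delta(L)\log N\to0$. By \eqref{eq:t},
\[
 \tr(ft(s))=\tr f_s+\int_0^s\tr(f_{s-u}\,\mathrm dK\,t),\qquad\|f_v\|_\infty^2\le C\min(\sqrt N,1/v)e^{-cv}.
\]
The Burkholder inequality, \eqref{eq:QV} and Lemma \ref{lem:apriori} give $\|\tr(ft(s))\|_{L^n}^2\le C_n\delta(s)$. Averaging over signs $f_j=\pm1$ gives $\E\sum|t_{jj}(s)|^2\le C\delta(s)$. This proves the first two claims.

Now let $|f|\le C$. In the differential of $\tr(gtgt)$ with $g=f_{L-u}$, the damping cancels and we are left with
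\[
 2\tr(gtg\,\mathrm dK\,t)-\sum_{j,l}\Gf_{jl}g_jt_{jj}g_lt_{ll}\,\mathrm du .
\]
The sum is at most $Ce^{-c(L-u)}\log N\sum|t_{jj}|^2$. With \eqref{eq:QV}, we get $\E|\tr(ftft)|\le C\delta(L)\log N+C\delta(L)^{1/2}$, which proves the third claim.

For the last claim, write $\|tft\|_{\HS}^2=\tr(f^*XfQ)$. By \eqref{eq:frozen}, we may replace $X$ by $X(L-\ell)$ with an error $o(G^2)$. The result is $\|Bt(L)\|_{\HS}^2$, where $B=X(L-\ell)^{1/2}f$ satisfies $\|B\|_{\HS}^2=O(G)$. We have
\[
 Bt(L)=Be^{-\ell\Lambda'/2}t(L-\ell)+\int_{L-\ell}^LBe^{-(L-u)\Lambda'/2}\mathrm dK\,t .
\]
By \eqref{eq:QV}, its Hilbert--Schmidt norm is at most $Ce^{-c\ell}G+o(G)$. Finally, $\tau_NG=O(1)$ and $\ell$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
We condition on $D$. A linear combination $\sum c_ip^{\rm out}(z,x_i)$ has the form $\varphi^Tt\psi$, with $\varphi_j=D_{jj}e^{i\beta_jz}\beta_j^{-1/2}\sum_ic_i\phi_j(x_i)$. The vectors $f=N|\varphi|^2$ and $h=N|\psi|^2$ satisfy $f\le Cw$ and $h\le C$, and $\varpi(f)\varpi(h)=\sum c_i\bar c_j\mathsf K_N(x_i,x_j)$. By the Cram\'er--Wold device, it suffices to show that $N\sqrt{\tau_N}\varphi^Tt\psi$ is asymptotically distributed as $(\varpi(f)\varpi(h)\mathcal T_\tau)^{1/2}\xi_0$, where $\xi_0$ is a standard complex Gaussian variable independent of $\mathcal T_\tau$.

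By the first symmetry, this variable has the law of
\[
 \mathsf u=\sum_{j,l}\mathsf A_{jl}\,\omega_j\bar\omega_l,\qquad\mathsf A=N\sqrt{\tau_N}\,\diag(\varphi)\,t\,\diag(\psi),
\]
where the $\omega_j$ are uniform phases, independent of each other and of $t$. By hypercontractivity, the moments of $\mathsf u$ given $t$ are bounded by powers of $|\tr\mathsf A|+\|\mathsf A\|_{\HS}$, and $\|\mathsf A\|_{\HS}^2\le C\tau_NG_w$. Lemmas \ref{lem:apriori} and \ref{lem:incoherent} show that all moments of $\mathsf u$ are bounded. It thus suffices to prove convergence in distribution. The same bound and \eqref{eq:tail} show that the part $\varphi\one_{w>J}$ contributes $O(J^{-1/4})+o(1)$ to $\mathsf u$. In view of \eqref{eq:pi}, we may assume that $f$ is bounded.

By Lemma \ref{lem:incoherent} and Proposition \ref{prop:profile}, applied to $t$ and $t^T$, all of the following quantities are then $o(1)$:
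\[
 \tr\mathsf A,\qquad\sum_j|\mathsf A_{jj}|^2,\qquad\tr\mathsf A^2,\qquad\|\mathsf A^2\|_{\HS},\qquad\max_j\sum_l\big(|\mathsf A_{jl}|^2+|\mathsf A_{lj}|^2\big).
\]
The first two show that the diagonal of $\mathsf A$ is negligible. The last one allows us to use the invariance principle \cite{MOO}. It states that the law of a multilinear polynomial of bounded degree and variance in independent, bounded, orthonormal ensembles is asymptotically unchanged when the ensembles are replaced by Gaussian ones, provided that the largest influence tends to zero. We may therefore replace $\mathsf u$ by $\xi^T\mathsf A\bar\xi$, where $\xi$ is a standard complex Gaussian vector.

Given $t$, the cumulant of order $m$ of $2\operatorname{Re}(\bar\lambda\,\xi^T\mathsf A\bar\xi)$ is $(m-1)!\tr(\bar\lambda\mathsf A+\lambda\mathsf A^*)^m$. Every word that does not alternate cyclically between $\mathsf A$ and $\mathsf A^*$ has trace $o(1)$, by the bounds on $\tr\mathsf A$, $\tr\mathsf A^2$ and $\|\mathsf A^2\|_{\HS}$. The alternating words give the corresponding cumulants for $\xi'^T\mathsf A\bar\xi$, with $\xi'$ an independent copy of $\xi$. These laws have exponential tails, so they are determined by their cumulants. We may thus replace $\mathsf u$ by $\xi'^T\mathsf A\bar\xi$, which has the law of $|\mathsf A\bar\xi|\,\xi_0$.

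It remains to identify the law of $|\mathsf A\bar\xi|^2$. Let $\mathsf s=\sqrt N\diag(\psi)$ and $\Delta=X[f]-\varpi(f)X$. Given $t$, the difference
\[
 |\mathsf A\bar\xi|^2-\varpi(f)\,\tau_N|t\,\mathsf s\,\bar\xi|^2
\]
has mean $\tau_N\tr(h\Delta)$ and variance at most $C\tau_N^2\|\Delta\|_{\HS}^2$. Both are $o(1)$ by Proposition \ref{prop:profile}. Given $t$, the variable $|t\,\mathsf s\,\bar\xi|^2$ has the law of $|\mathsf s\,t^T\bar\xi|^2$, since the two matrices have the same singular values. Proposition \ref{prop:profile} for $t^T$ gives in the same way
\[
 \tau_N|\mathsf s\,t^T\bar\xi|^2=\varpi(h)\,\tau_N|t^T\bar\xi|^2+o(1).
\]
Finally, $\tau_N|t^T\bar\xi|^2$ has the law of $\tau_N\sum T_aE_a$. For $\tau>0$, it converges to $\mathcal T_\tau$ by Theorem \ref{thm:cross}. For $\tau=0$, its conditional mean $\tau_NG$ tends to $1$ by Theorem \ref{thm:diff}, and its conditional variance is at most $\tau_N^2G=o(1)$.
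\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scint}]
Every subsequence has a further subsequence along which $\mathsf K_N(x,x)$ converges to a positive limit. The formula then follows from Theorem \ref{thm:field} and $\E|\xi_0|^4=2$. For $\tau>0$, we have $\operatorname{Var}\mathcal T_\tau\ge\tau^2\,\E\sum T_a(\tau)^2>0$. The limiting field is circular, and a circular Gaussian variable has scintillation index $1$. So the limit is not Gaussian.
\end{proof}

\section{Conclusions}

For the Helmholtz equation in a wide waveguide, Gaussian speckle is an intermediate asymptotic. It holds once the ballistic wave has disappeared and as long as many channels transmit. At lengths comparable to $N\ltr$, it gives way to a non-Gaussian law that depends on the medium only through $\ltr$. The same analysis proves Ohm's law and the bimodal law, and shows that the DMPK model gives the correct limit of the transmission eigenvalues without its isotropy hypothesis.

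Our results have three limitations. The weak-coupling limit is taken before $W\to\infty$, and we give no estimate on $\eps_0$. The deeply localized range $L\gg N\ltr$ is not treated. The geometry is two-dimensional and confined: a three-dimensional guide would require the analogue of \eqref{eq:rates2} for its cross-section, and an open medium would require other methods.

\end{document}
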